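\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\Der}{\operatorname{Der}}

\title[Log-elementary reduction of line foliations]
{A Short Proof of the Log-Elementary Reduction of Line Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

We give a short proof of the reduction of singularities of
three-dimensional line foliations due to Cano, Roche and Spivakovsky
\cite{CRS}. The proof turns a few rational functions attached to the
foliation into monomials, the main one being a divergence. A single
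construction then yields both the local and the global theorem of
\cite{CRS}.

Throughout, $k$ is an algebraically closed field of characteristic zero
and $M_0$ is a projective variety over $k$, of dimension $n\geq1$, with
function field $K$. The local statement is the following one.

\begin{theorem}[Local Uniformization]\label{th:local}
Suppose that $n=3$. Let $\cL\subset\Der_kK$ be a line foliation and
$\nu$ a $k$-valuation of $K$. Then some finite composition
$M\to M_0$ of blow-ups with non-singular centers makes $\cL$
log-elementary at the center of $\nu$ in $M$.
\end{theorem}

The terminology is that of \cite{CRS}, and all points are closed points.
A \emph{line foliation} is a $K$-subspace $\cL\subset\Der_kK$ of
dimension one. It is \emph{log-elementary} at $P\in M$ if the local ring
$(\cO,\cM)$ of $M$ at $P$ is regular and, for some regular system of
parameters $z_1,\dots,z_n$ and some $0\leq e\leq n$, it contains a
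vector field
\begin{equation}\label{eq:logelem}
\xi=\sum_{i\leq e}a_iz_i\frac{\partial}{\partial z_i}
   +\sum_{i>e}a_i\frac{\partial}{\partial z_i},
\qquad a_i\in\cO,\quad (a_1,\dots,a_n)\not\subset\cM^2 .
\end{equation}
It is log-elementary at an irreducible subvariety if it is so at the
general points of that subvariety.

The global statement is proved in \cite{CRS} for $n=3$. Our argument
needs no restriction on the dimension.

\begin{theorem}\label{th:global}
Let $\cL\subset\Der_kK$ be a line foliation. There are a non-singular
projective variety $M$ and a birational morphism $M\to M_0$ such that
every point of $M$ is log-elementary for $\cL$.
\end{theorem}

The case of surfaces goes back to Seidenberg \cite{Sei}, and
log-elementary points come from Cano's work \cite{Can}. The proof in
\cite{CRS} separates the valuations by rank, rational rank and
dimension. It follows Newton--Puiseux polygons of vector fields through
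the blow-ups, treats formal maximal contact apart, and globalizes by
Piltant's patching theorem \cite{Pil}. If weighted blow-ups or quotient
singularities are allowed, one can ask for more, namely a non-nilpotent
linear part. In dimension three this is achieved by Panazzolo \cite{Pan}
and McQuillan--Panazzolo \cite{MP}, and again by Rebelo--Reis \cite{RR},
who build on \cite{CRS}. Over $\mathbb C$, a reduction of this kind on a
model with finite quotient charts is now available in any dimension: see
Guo--Hou--Xie \cite[Theorem 3.5 and Appendix C]{GHX}, where the argument
goes through valuations, and the earlier work cited there. We neither
use nor reprove these sharper final forms.

Here is the plan of the proof. Fix a transcendence basis
$\by=(y_1,\dots,y_n)$ of $K/k$ and write $D_j=\partial/\partial y_j$.
In Part 1 we introduce \emph{triangular models}. These are normal
crossings pairs whose logarithmic forms have local bases
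$du_1/u_1,\dots,du_n/u_n$ with $u_j\in k[y_1,\dots,y_j]$. We transform
them in two ways only: we blow up the intersection of two components of
the divisor, or we enlarge the divisor. This is enough to turn any
rational function into a monomial.

Part 2 deals with the foliation. We say that a derivation
$\partial\ne0$ of $K/k$ is \emph{adapted to} $\by$ if
\begin{equation}\label{eq:adapted}
D_l(\partial y_i)=0\qquad\text{whenever } l\geq i+2 .
\end{equation}

\begin{theorem}\label{th:triangular}
Let $(X,E)$ be a triangular model for $\by$, and suppose that $\cL$
contains a derivation adapted to $\by$. There is a transformation
$(X',E')\to(X,E)$ such that $\cL$ is log-elementary at every point of
$X'$.
\end{theorem}

To see the idea, take $n=3$ and $\partial=D_1+BD_2+CD_3$. The
coefficients $B,C$ change in a complicated way under triangular changes
of coordinates, but the two functions
\[
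D_3B\qquad\text{and}\qquad D_2B+D_3C
\]
do not. The first is multiplied by a monomial, and the second changes by
a combination of the new coefficients. So we can make them monomials
once and for all. As they are built from first derivatives of the
coefficients, they lead to the bound one on the order.

In Part 3 we produce the triangular models needed to deduce Theorems
\ref{th:local} and \ref{th:global}. No theorem on resolution or patching
is used for Theorems \ref{th:global} and \ref{th:triangular}. For
Theorem \ref{th:local} we use Hironaka's theorem to make $M_0$
non-singular, and the resolution of curves by point blow-ups.

Several ingredients are borrowed. Working on the first variables while
the last ones are kept fixed is Zariski's method \cite{Zar}, also
followed in \cite{CRS}. It is observed in \cite[\S6.1]{CRS} that one
coefficient of the vector field transforms like a function; Lemma
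\ref{lem:formulas} below is in the same spirit. Resolution by
projections and toroidal modifications is the approach of
Abramovich--de Jong \cite{AJ} and Bogomolov--Pantev \cite{BP}. Treating
the derivative of a polynomial before the polynomial itself is the
device of Thom's lemma and of the cell decompositions of Cohen
\cite{Coh} and Denef \cite{Den}. Saturating an ideal by relative
logarithmic derivations, and making the result monomial by modifying
the base, comes from Abramovich--Temkin--W\l odarczyk \cite{ATW}. All
that we need of these ideas is proved below.

\part{Monomialization of functions}

In Parts 1 and 2 the transcendence basis $\by$ is fixed. We put
$S_j=k[y_1,\dots,y_j]$ and $S_0=k$.

\section{Triangular models}

Consider a pair $(X,E)$, where $X$ is a non-singular quasi-projective
variety with function field $K$ and $E$ is a simple normal crossings
divisor, possibly empty. The ring $R=\Gamma(X\setminus E,\cO_X)$ is
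integrally closed in $K$. Its units will be called \emph{monomials}.

At a point $P\in X$ we write $(\cO,\cM)$ for the local ring, and we
choose a regular system of parameters $z_1,\dots,z_n$ such that $E$ is
given by $z_1\cdots z_e=0$. The units of
$R_P=\cO[(z_1\cdots z_e)^{-1}]\supset R$ are the \emph{monomials at}
$P$. They are the products of a unit of $\cO$ and integer powers of
$z_1,\dots,z_e$. The \emph{logarithmic forms} at $P$ make up the free
$\cO$-module with basis $dz_i/z_i$ ($i\leq e$), $dz_i$ ($i>e$), and the
\emph{logarithmic vector fields} make up its dual. If $m$ is a monomial
at $P$, then $dm/m$ is logarithmic, that is,
\begin{equation}\label{eq:monomial}
\eta(m)\in m\cO\qquad\text{for every logarithmic vector field }\eta .
\end{equation}

\begin{definition}
A \emph{frame} at $P$ is a list of monomials $\bu=(u_1,\dots,u_n)$, with
$u_j\in S_j$, such that $du_1/u_1,\dots,du_n/u_n$ is a basis of the
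logarithmic forms at $P$. The pair $(X,E)$ is a \emph{triangular model}
for $\by$ if $S_n\subset R$ and there is a frame at every point.
\end{definition}

A frame at $P$ is a frame at all nearby points. Hence any family of
frames covering $X$ has a finite subfamily covering $X$.

\subsection{The vector fields of a frame}
Let $\bu$ be a frame at a point $P$ of a triangular model. Put
$\lambda_j=D_j(u_j)/u_j\in R$ and $\lambda=\lambda_1\cdots\lambda_n$.
The Jacobian matrix of $\bu$ with respect to $\by$ is triangular, so
\begin{equation}\label{eq:volume}
\omega:=\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_n}{u_n}
=\lambda\,dy_1\wedge\dots\wedge dy_n .
\end{equation}
Since the $y_i$ lie in $R_P$, we have
$dy_1\wedge\dots\wedge dy_n\in R_P\,\omega$. Thus $1/\lambda\in R_P$,
and \emph{each $\lambda_j$ is a monomial at $P$}.

Let $\eta_1,\dots,\eta_n$ be the basis of logarithmic vector fields dual
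to the $du_j/u_j$. These fields commute, since their brackets kill every
$u_j$. Inverting the Jacobian matrix gives
\begin{equation}\label{eq:eta}
\eta_j\in\lambda_j^{-1}D_j+\sum_{l>j}KD_l .
\end{equation}
In particular $\eta_j,\dots,\eta_n$ kill $S_{j-1}$. They form a basis of
the module $T_j$ of logarithmic vector fields at $P$ that kill
$S_{j-1}$, because such a field kills $u_1,\dots,u_{j-1}$.

The functions $y_1,\dots,y_{j-1},u_j,\dots,u_n$ have independent
differentials, so they form a transcendence basis of $K/k$. In this
basis $\eta_l=u_l\,\partial/\partial u_l$ for $l\geq j$. Therefore
\emph{the derivations $\eta_j,\dots,\eta_n$ of $K$ depend only on
$u_j,\dots,u_n$}.

\subsection{Blow-ups and enlargements}
We use two operations on pairs.
\begin{enumerate}
\item[a)] A \emph{combinatorial blow-up} has as its center the
intersection of two components of $E$. The new divisor is the reduced
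inverse image of $E$.
\item[b)] An \emph{enlargement} keeps $X$ and replaces $E$ by a larger
simple normal crossings divisor.
\end{enumerate}

\begin{definition}
Let $(X,E)$ be a triangular model and $0\leq j\leq n$. A finite
composition $\pi:(X',E')\to(X,E)$ of these operations is a
\emph{$j$-transformation} if, for every $P'\in X'$ and every frame $\bu$
at $\pi(P')$, there is a frame $\bu'$ at $P'$ with $u'_l=u_l$ for all
$l>j$. A \emph{transformation} is an $n$-transformation.
\end{definition}

In this situation $R\subset R'$ and $R_{\pi(P')}\subset R'_{P'}$. So
monomials remain monomials, and $(X',E')$ is triangular. A composition
of $j$-transformations is a $j$-transformation, and a $j$-transformation
is an $l$-transformation for every $l\geq j$.

A combinatorial blow-up is a $0$-transformation. Indeed, in a chart
$z_2=z_1v$ we have $dz_2/z_2=dz_1/z_1+dv/v$, which shows that a basis of
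logarithmic forms pulls back to a basis. We also need the following
classical fact (compare \cite{Gow}).

\begin{lemma}\label{lem:order}
Let finitely many divisors supported on $E$ be given. After finitely
many combinatorial blow-ups, their pull-backs are totally ordered near
each point.
\end{lemma}

\begin{proof}
An inequality between divisors is preserved by pull-back, so it suffices
to treat two divisors. Let $\sum g_iE_i$ be their difference. Call
$(E_i,E_l)$ a \emph{bad pair}, of weight $g_i-g_l$, if
$E_i\cap E_l\neq\emptyset$ and $g_i>0>g_l$. We have to remove all bad
pairs.

Blow up $E_i\cap E_l$ for a bad pair of maximal weight. This pair
disappears. The exceptional components have coefficient $g_i+g_l$, which
lies strictly between $g_l$ and $g_i$. A new bad pair consists of an
exceptional component and the strict transform of some $E_s$ meeting
$E_i\cap E_l$. Its weight is smaller than that of the old bad pair
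$(E_i,E_s)$ if $g_s<0$, and smaller than that of the old bad pair
$(E_s,E_l)$ if $g_s>0$. So either the maximal weight drops, or it is
attained by fewer pairs.
\end{proof}

\subsection{Prepared functions}
Let $1\leq j\leq n$ and $h\in K$. At a point $P$, we denote by $I_j(h)$
the smallest $\cO$-submodule of $K$ that contains $h$ and is stable
under $T_j$. For any frame at $P$, it is generated by the derivatives
$\eta_j^{p_j}\cdots\eta_n^{p_n}h$, with all $p_l\geq0$.

\begin{definition}
A non-zero function $h\in R$ is \emph{$j$-prepared at $P$} if $I_j(h)$
is generated by one monomial at $P$. It is \emph{$j$-prepared} if this
holds at every point of $X$.
\end{definition}

Write $h=mh^*$, where $m$ is a monomial at $P$ and $h^*\in\cO$ is
divisible by none of $z_1,\dots,z_e$. Thus $m$ is a local equation of
the part of $\operatorname{div}(h)$ supported on $E$. By
\eqref{eq:monomial} we have $I_j(h)=mI_j(h^*)$. Moreover
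$h^*\in I_j(h^*)\subset\cO$, and a monomial in $\cO$ that divides $h^*$
is a unit. Hence
\begin{equation}\label{eq:prepared}
h\text{ is $j$-prepared at }P
\iff I_j(h^*)=\cO\iff I_j(h)=m\cO .
\end{equation}

\begin{lemma}\label{lem:prepared}
Let $g,h\in R$ be non-zero.
\begin{enumerate}
\item If $gh$ is $j$-prepared at $P$, then so is $h$.
\item If $h$ is $j$-prepared at $P$, then after a
$(j-1)$-transformation it is $j$-prepared at every point over $P$, with
the same generator of $I_j(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $z_i$ are prime, so we may take $(gh)^*=g^*h^*$. Then
$\cO=I_j(g^*h^*)\subset I_j(h^*)$.

(2) We can keep $u_j,\dots,u_n$ in the frame. This keeps
$\eta_j,\dots,\eta_n$, and hence the generators
$\eta_j^{p_j}\cdots\eta_n^{p_n}h$ of $I_j(h)$.
\end{proof}

\section{Preparation and monomialization}

This section is devoted to the following result.

\begin{proposition}\label{prop:functions}
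The following statements hold for every triangular model.
\begin{enumerate}
\item[$(P_j)$] For $1\leq j\leq n$, every non-zero $h\in R$ becomes
$j$-prepared after a suitable $(j-1)$-transformation.
\item[$(Q_j)$] For $0\leq j\leq n$, every non-zero $f\in S_j$ becomes a
monomial after a suitable $j$-transformation.
\end{enumerate}
\end{proposition}

Statement $(Q_0)$ is trivial. We assume $(Q_{j-1})$, and we prove first
$(P_j)$ and then $(Q_j)$.

\subsection{Preparation}
Fix finitely many frames covering $X$, and let $\bu$ be one of them. The
function $h$ is algebraic over $k(y_1,\dots,y_{j-1},u_j,\dots,u_n)$.
Clearing denominators in its minimal polynomial, we get
\[
N+N_1h+\dots+N_dh^d=0,\qquad
N,N_i\in S_{j-1}[u_j,\dots,u_n]\subset R,\quad N\neq0 .
\]
So $h$ divides $N$ in $R$. Write $N$ as a finite sum
\[
N=\sum_\alpha c_\alpha\bu^\alpha,\qquad
\bu^\alpha=u_j^{\alpha_j}\cdots u_n^{\alpha_n},\quad
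0\neq c_\alpha\in S_{j-1}.
\]
Apply $(Q_{j-1})$ to the product of all the $c_\alpha$, for all the
fixed frames. Every term $c_\alpha\bu^\alpha$ becomes a monomial. Then
apply Lemma \ref{lem:order} to the divisors of these terms. Altogether
we have performed a $(j-1)$-transformation.

Each point $P$ of the new model has a frame that ends with
$u_j,\dots,u_n$, for one of the fixed frames $\bu$. For the
corresponding $N$ we have
\[
\eta_l(c_\alpha\bu^\alpha)=\alpha_l\,c_\alpha\bu^\alpha,
\qquad l=j,\dots,n .
\]
Since $k$ has characteristic zero, distinct terms have distinct lists of
eigenvalues. Each term is therefore obtained from $N$ by applying a
polynomial in $\eta_j,\dots,\eta_n$ with coefficients in $k$. Thus
$I_j(N)$ is generated by the terms $c_\alpha\bu^\alpha$, and one of them
divides the others at $P$. So $N$ is $j$-prepared at $P$, and so is $h$
by Lemma \ref{lem:prepared}(1). This proves $(P_j)$.

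\subsection{End of the proof of Proposition \ref{prop:functions}}
We prove $(Q_j)$ by induction on the degree of $f$ in $y_j$. In degree
zero we use $(Q_{j-1})$. Otherwise $D_jf$ is non-zero and has smaller
degree, so a $j$-transformation makes it a monomial. By $(P_j)$ we may
assume in addition that $f$ is $j$-prepared.

Let $H$ be the effective divisor obtained from $\operatorname{div}(f)$
by deleting the components of $E$. We claim that passing from $E$ to
$E+H$ is an enlargement and a $j$-transformation. This will finish the
proof, since $f$ is a monomial for $E+H$.

At points outside $H$ nothing changes. Take $P\in H$ and a frame $\bu$
at $P$. Write $f=mf^*$ as above, so that $f^*\in\cM$ is an equation of
$H$. By \eqref{eq:eta}, we have $\eta_lf=0$ for $l>j$, and
$\eta_jf=D_j(f)/\lambda_j$ is a monomial at $P$. By \eqref{eq:monomial},
the module generated by $f$ and $\eta_jf$ is then stable under $T_j$.
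Hence \eqref{eq:prepared} gives
\[
f\cO+\eta_j(f)\cO=I_j(f)=m\cO .
\]
As $f/m\in\cM$, the function
\[
\frac{\eta_jf}{m}=\eta_jf^*+f^*\,\frac{\eta_jm}{m}
\]
is a unit of $\cO$, and so is $\eta_jf^*$. But $\eta_j$ sends
$\cM^2+(z_1,\dots,z_e)$ into $\cM$. Therefore $z_1,\dots,z_e,f^*$ is
part of a regular system of parameters. This shows that $E+H$ has simple
normal crossings.

Now replace $u_j$ by $f$ in $\bu$. The form $\omega$ is replaced by
$(\eta_jf/f)\,\omega$, which is a unit times $\omega/f^*$. This
generates the logarithmic $n$-forms of $E+H$ at $P$. So the new list is
a frame at $P$ for $E+H$, and only its $j$-th entry has changed. The
claim follows. \qed

\begin{corollary}\label{cor:monomial}
Any finite set of non-zero elements of $K$ becomes a set of monomials
after a suitable transformation.
\end{corollary}

\begin{proof}
Choose $0\neq f\in S_n$ such that the given elements and their inverses
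are integral over $S_n[1/f]$. After applying $(Q_n)$ we have
$S_n[1/f]\subset R$, and $R$ is integrally closed in $K$.
\end{proof}

\part{Reduction of the foliation}

In this part we prove Theorem \ref{th:triangular}. Let $\partial\in\cL$
be adapted to $\by$, and put
\[
b_i=\partial y_i,\qquad s_i=D_{i+1}b_i\quad(i<n),\qquad
\Delta=\sum_{i=1}^nD_ib_i .
\]
These functions do not depend on the model. By Corollary
\ref{cor:monomial} we may assume that
\begin{equation}\label{eq:standing}
\text{each of the functions $b_i$, $s_i$, $\Delta$ is zero or a
monomial.}
\end{equation}
This property persists under all further transformations.

\section{The Jacobian matrix of the vector field}

Let $\bu$ be a frame at a point $P$. Then
\[
\partial=\sum_{i=1}^nA_i\eta_i,\qquad
A_i=\frac{\partial(u_i)}{u_i}
=\lambda_ib_i+\sum_{p<i}\frac{D_pu_i}{u_i}\,b_p\ \in R .
\]
We compute the trace of the matrix $(\eta_lA_i)$ and its entries with
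$l>i$.

\begin{lemma}\label{lem:formulas}
If $l>i$, then $\eta_lA_i$ is zero or a monomial at $P$. Moreover
\begin{equation}\label{eq:divergence}
\sum_{i=1}^n\eta_iA_i
=\Delta+\sum_{i=1}^n\frac{\eta_i\lambda}{\lambda}\,A_i,
\qquad\text{where }\ \frac{\eta_i\lambda}{\lambda}\in\cO .
\end{equation}
\end{lemma}

\begin{proof}
For $l>i$, the derivation $D_l$ kills $k(y_1,\dots,y_i)$, and by
\eqref{eq:adapted} it kills $b_p$ for $p<i$. So
$D_lA_i=\lambda_iD_lb_i$. From \eqref{eq:adapted} and \eqref{eq:eta} we
obtain
\[
\eta_{i+1}A_i=\frac{\lambda_i}{\lambda_{i+1}}\,s_i,
\qquad \eta_lA_i=0\quad(l\geq i+2),
\]
which gives the first assertion. For the second, take the Lie derivative
of \eqref{eq:volume} along $\partial$. It sends $du_i/u_i$ to $dA_i$ and
$dy_i$ to $db_i$. We get
$(\sum_i\eta_iA_i)\,\omega=(\partial(\lambda)/\lambda+\Delta)\,\omega$.
Finally $\eta_i(\lambda)/\lambda\in\cO$ by \eqref{eq:monomial}.
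\end{proof}

\section{Getting log-elementary points}

\subsection{A criterion}
The next proposition is the central step of the proof.

\begin{proposition}\label{prop:criterion}
Let $\bu$ be a frame at $P$. Suppose that each non-zero $A_j$ is
$j$-prepared at $P$, say $I_j(A_j)=m_j\cO$, and that one of these
monomials $m_j$ divides the others at $P$. Then $\cL$ is log-elementary
at $P$.
\end{proposition}

\begin{proof}
Let $\mathfrak a\subset K$ be the $\cO$-module generated by all the
$A_i$ and all their first derivatives $\eta_lA_i$. Let
$\mathfrak b\subset\mathfrak a$ be the submodule generated by the
monomials at $P$ that belong to $\mathfrak a$. By \eqref{eq:monomial},
the module $\mathfrak b$ is stable under every $\eta_l$. By Lemma
\ref{lem:formulas} and \eqref{eq:standing},
\begin{equation}\label{eq:inb}
\Delta\in\mathfrak b,\qquad\eta_lA_i\in\mathfrak b\quad(l>i).
\end{equation}

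We show by descending induction on $j$ that
$I_j(A_j)\subset\mathfrak b$. Suppose this is known for all indices
$i>j$. For these indices $A_i$ and $\eta_iA_i$ lie in $\mathfrak b$.
Consider
\[
\mathfrak c=\mathfrak b+\sum_{i\leq j}\cO A_i+\sum_{i<j}\cO\,\eta_iA_i
\ \subset\ \mathfrak a .
\]
Let us check that $\mathfrak c$ is stable under $\eta_l$ for every
$l\geq j$. If $i<l$, then \eqref{eq:inb} gives
\[
\eta_lA_i\in\mathfrak b,\qquad
\eta_l(\eta_iA_i)=\eta_i(\eta_lA_i)\in\mathfrak b .
\]
The only derivative of a generator that remains is $\eta_jA_j$. It lies
in $\mathfrak c$, because all the other terms of \eqref{eq:divergence}
do. Hence $I_j(A_j)\subset\mathfrak c\subset\mathfrak a$. Since
$I_j(A_j)$ is zero or is generated by a monomial at $P$, it is contained
in $\mathfrak b$. This completes the induction.

Let $m$ be the monomial $m_j$ that divides the others. We have just seen
that $m\in\mathfrak a$. All the $A_i$ lie in $m\cO$, so
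\[
\xi=\frac1m\,\partial=\sum_{i=1}^n\frac{A_i}{m}\,\eta_i\in\cL
\]
is a logarithmic vector field at $P$. If every $A_i$ were in $m\cM^2$,
then every $\eta_lA_i$ would be in $m\cM$, by \eqref{eq:monomial} and
the Leibniz rule. This would give $m\in\mathfrak a\subset m\cM$, which
is absurd. So the ideal of the coefficients of $\xi$ is not contained in
$\cM^2$. This ideal is the same in every basis of logarithmic vector
fields, and \eqref{eq:logelem} follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:triangular}}
We prepare the coefficients one after another, starting from the last.
Say that a frame $\bu$ is \emph{$j$-good} if, for every $l\geq j$, the
function $\partial(u_l)/u_l$ is zero or $l$-prepared. Every frame is
$(n+1)$-good.

Let $1\leq j\leq n$, and suppose that $X$ is covered by $(j+1)$-good
frames. Choose finitely many of them that cover $X$, and apply $(P_j)$
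to the product of their non-zero functions $\partial(u_j)/u_j$. Each of
these functions becomes $j$-prepared, by Lemma \ref{lem:prepared}(1).
We have used a $(j-1)$-transformation. So every point of the new model
has a frame that shares its entries $u_j,\dots,u_n$ with one of the
chosen frames. By Lemma \ref{lem:prepared}(2), this frame is $j$-good.

After $n$ such steps, the model is covered by finitely many $1$-good
frames. For each of them and each non-zero $A_j$, take the part of
$\operatorname{div}(A_j)$ supported on $E$. By \eqref{eq:prepared}, its
local equations generate $I_j(A_j)$. Apply Lemma \ref{lem:order} to
these divisors. This is a $0$-transformation, so it preserves the frames
and, by Lemma \ref{lem:prepared}(2), the generators of the $I_j(A_j)$.
Now Proposition \ref{prop:criterion} applies at every point. \qed

\part{Local uniformization and globalization}

It remains to find triangular models and adapted derivations to which
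Theorem \ref{th:triangular} can be applied.

\section{Local uniformization}

In this section $n=3$ and we prove Theorem \ref{th:local}. By Hironaka's
theorem \cite{Hir}, there is a finite composition $M_1\to M_0$ of
blow-ups with non-singular centers such that $M_1$ is non-singular.
Choose a point $P$ in the center of $\nu$ in $M_1$ and a regular system
of parameters $z_1,z_2,z_3$ at $P$, and put $y_i=1+z_i$. On some open
neighborhood $X$ of $P$, the $y_i$ are invertible and the $dy_i$ form a
basis of the differential forms. Then $(X,\emptyset)$ is a triangular
model, with the frame $\by$ at every point.

Choose $0\neq\partial\in\cL$ with $\partial y_1\in\{0,1\}$. For $n=3$,
condition \eqref{eq:adapted} only asks that $D_3(\partial y_1)=0$, so
$\partial$ is adapted to $\by$. Theorem \ref{th:triangular} gives a
sequence of blow-ups $X'\to X$, centered at non-singular curves, such
that $\cL$ is log-elementary at every point of $X'$.

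We extend this sequence over $M_1$, one blow-up at a time. At each step
the center is a non-singular closed curve, possibly disconnected, in the
inverse image of $X$. Its closure in the projective model can be
singular only outside that open set. Finitely many blow-ups of points
outside that open set make the closure non-singular, and then we blow it
up.

We obtain a composition $M\to M_1$ of blow-ups with non-singular centers
in which the inverse image of $X$ is $X'$. The center $Y$ of $\nu$ in
$M$ maps onto the center of $\nu$ in $M_1$, which contains $P$. So
$Y\cap X'$ is a dense open subset of $Y$, and $\cL$ is log-elementary at
$Y$. \qed

\section{Globalization}

In this section $n$ is arbitrary and we prove Theorem \ref{th:global}.
The starting model is provided by Part 1, applied in dimension $n+1$.

\begin{proposition}\label{prop:model}
For every transcendence basis $\by$ of $K/k$ there is a triangular model
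$(X,E)$, with $X$ projective, such that the birational map
$X\dashrightarrow M_0$ is a morphism.
\end{proposition}

\begin{proof}
By the primitive element theorem, $K$ is the function field of a
hypersurface $f=0$, where $f\in k[y_1,\dots,y_n,y_{n+1}]$ is irreducible
and the first $n$ coordinates restrict to the given basis. The variety
$(\mathbb P^1)^{n+1}$, with the divisors $y_i=0$ and $y_i=\infty$, is a
triangular model for $(y_1,\dots,y_{n+1})$: the coordinates are a frame
at every point. By Proposition \ref{prop:functions}, we can transform it
into a projective triangular model $(W,F)$ on which $f$ is a monomial.

The strict transform $X$ of the hypersurface is then a component of $F$.
So $X$ is non-singular and projective, its function field is $K$, and
$E=(F-X)|_X$ has simple normal crossings.

Let $(u_1,\dots,u_{n+1})$ be a frame of $(W,F)$ at a point $P\in X$. A
non-zero element of $S_n$ has order zero along $X$, since
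$y_1,\dots,y_n$ are algebraically independent on $X$. Hence, for
$j\leq n$, the monomials $y_j$ and $u_j$ restrict to monomials of
$(X,E)$, and $du_j/u_j$ has no residue along $X$. Consider the residue
sequence of vector bundles
\[
0\longrightarrow\Omega^1_X(\log E)\longrightarrow
\Omega^1_W(\log F)|_X\longrightarrow\cO_X\longrightarrow0 .
\]
The forms $du_1/u_1,\dots,du_n/u_n$ lie in the first bundle, which has
rank $n$, and they are linearly independent at $P$. So
$(u_1,\dots,u_n)$ is a frame of $(X,E)$ at $P$, and $(X,E)$ is
triangular.

Finally, embed $M_0$ in $\mathbb P^r$ and write the map
$X\dashrightarrow M_0$ as $(t_0:\dots:t_r)$, with $t_i\in K$. By
Corollary \ref{cor:monomial} and Lemma \ref{lem:order}, after a
transformation the non-zero $t_i$ are monomials, and at each point one
of them divides the others. The map is then a morphism.
\end{proof}

Now take any $0\neq\partial\in\cL$. We choose $\by$ as one does when
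reducing a differential system to equations of higher order. Start with
any $y_1\in K\setminus k$. Suppose that $y_1,\dots,y_i$ have been
chosen, with $i<n$. If $\partial y_i$ is transcendental over
$k(y_1,\dots,y_i)$, put $y_{i+1}=\partial y_i$. Otherwise let $y_{i+1}$
be any element of $K$ transcendental over that field.

In both cases $\partial y_i$ is algebraic over $k(y_1,\dots,y_{i+1})$,
so it is killed by $D_l$ for $l\geq i+2$. Thus $\partial$ is adapted to
$\by$. Apply Theorem \ref{th:triangular} to the model given by
Proposition \ref{prop:model}, and put $M=X'$. This variety is
non-singular and projective, it maps birationally onto $M_0$, and $\cL$
is log-elementary at all of its points. Theorem \ref{th:global} is
proved. \qed

\end{document}
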